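\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate{label={\normalfont(\arabic*)}}

\newcommand{\form}[1]{\langle #1 \rangle}
\newcommand{\pfister}[1]{\langle\!\langle #1 \rangle\!\rangle}
\newcommand{\ii}{\mathfrak{i}_1}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\Fb}{\overline{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{examples}[theorem]{Examples}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
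\numberwithin{equation}{section}

\begin{document}

\title{The quadratic Zariski problem for Pfister neighbours}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ and $q$ be anisotropic quadratic forms of the same dimension over a field of characteristic not $2$. The quadratic Zariski problem asks whether their quadrics are birational as soon as they are stably birational. We prove that this is so whenever $p$ or $q$ is a Pfister neighbour, and we prove Totaro's ruledness conjecture for all Pfister neighbours. More generally, we show that the subforms of a fixed codimension less than $2^r$ in a multiple of an $r$-fold Pfister form all define birational quadrics, and that half-neighbours of any dimension define birational quadrics. The main tool is a birational substitute for the Hopf fibrations which, unlike the latter, exists for Pfister forms of every dimension. It also shows that Pfister's multiplicative identity can be chosen so that division is rational on both sides.
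\end{abstract}

\maketitle

\section{Introduction} \label{SECintro}

Function fields of quadrics are among the main tools of the algebraic theory of quadratic forms, but most of what is known about them is insensitive to purely transcendental extension. Hoffmann's separation theorem \cite{Hoffmann1}, the theorems of Karpenko \cite{Karpenko2} and Karpenko--Merkurjev \cite{KM}, and Scully's extension of these results for quasilinear forms \cite{Scully} all concern the \emph{stable} birational type of a quadric. Much less is known about when two of these fields are actually isomorphic.

Let $F$ be a field of characteristic not $2$. For an anisotropic quadratic form $q$ of dimension $\geq 3$ over $F$, let $X_q$ be its projective quadric, $F(q)$ the function field of $X_q$, and $\ii(q)$ the Witt index of $q$ over $F(q)$. We write $X \sim Y$ if the varieties $X$ and $Y$ are birational over $F$, and we call $X$ \emph{ruled} if $X \sim Y \times \PP^1$ for some $Y$. The birational classification of quadrics is organized around the following two statements.

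\begin{problem}[The quadratic Zariski problem, see \cite{Ohm}] \label{PROBzariski}
Let $p$ and $q$ be anisotropic forms of the same dimension. If $X_p$ and $X_q$ are stably birational, are they birational?
\end{problem}

\begin{conjecture}[Totaro, {\cite[Conj. 1.1]{Totaro2}}] \label{CONJruled}
If $q$ is anisotropic and $\ii(q) > 1$, then $X_q$ is ruled.
\end{conjecture}

The converse of Conjecture \ref{CONJruled} is a theorem of Karpenko \cite{Karpenko1}. The basic test case for both statements is that of \emph{Pfister neighbours}, the forms similar to a subform of more than half the dimension of a Pfister form. All neighbours of a given Pfister form define stably birational quadrics, and these are the simplest stable birational classes. Ahmad and Ohm \cite{AO} settled the case of \emph{special} neighbours, those similar to $\rho \perp a\rho'$ for a Pfister form $\rho$ and a subform $\rho' \subset \rho$. Through their work and that of Roussey \cite{Roussey}, among others, the birational classification is known for forms of dimension at most $7$. In \cite{Totaro2}, Totaro gave further constructions for Pfister neighbours, neighbours of multiples of Pfister forms, and half-neighbours. He deduced Conjecture \ref{CONJruled} for forms of odd dimension $\leq 17$, of even dimension $\leq 10$, and of dimension $14$. For general neighbours of Pfister forms of dimension $\geq 32$, both statements remained open.

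The situation is different for quasilinear forms in characteristic $2$, where Totaro proved both statements in full \cite{Totaro1}. There the isotropic vectors of $q$ over $F(q)$ form a linear subspace, and the uniqueness of this subspace fibres the quadric into linear spaces. In characteristic not $2$ there is no such uniqueness. The Hopf maps attached to composition algebras supply fibrations of the same kind, but by Hurwitz's theorem these algebras have dimension at most $8$. In this article, we show that the fibrations nevertheless exist in all dimensions, and we deduce:

\begin{theorem} \label{THMmain}
Let $\pi$ be an $r$-fold Pfister form with $r \geq 1$, let $\psi$ be a form of dimension $\geq 2$, and suppose that $q := \pi \otimes \psi$ is anisotropic. Then there exists an $F$-variety $B$ such that
$$ X_p \sim B \times \PP^{2^r-c-1} $$
for every integer $c \in [0,2^r-1]$ and every subform $p \subset q$ of codimension $c$. In particular, the birational type of $X_p$ depends only on $q$ and $c$, and $X_p$ is ruled if $c \leq 2^r-2$.
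\end{theorem}

Taking $\psi$ to be binary, we obtain the solution of Problem \ref{PROBzariski} and Conjecture \ref{CONJruled} for Pfister neighbours:

\begin{corollary} \label{CORneighbours}
Let $\rho$ be an $s$-fold Pfister form with $s \geq 1$, let $a \in F^\times$, and let $p$ be an anisotropic neighbour of $\rho \perp -a\rho$ of dimension $2^s+m$, where $1 \leq m \leq 2^s$. Then:
\begin{enumerate}
\item $X_p \sim X_{\rho \perp \form{-a}} \times \PP^{m-1}$;
\item $X_p$ is ruled if and only if $\ii(p) > 1$;
\item For any anisotropic form $q$ with $\dim q \geq \dim p$, the following are equivalent:
\begin{enumerate}
\item[$\mathrm{(i)}$] $p$ is isotropic over $F(q)$;
\item[$\mathrm{(ii)}$] $X_p$ and $X_q$ are stably birational;
\item[$\mathrm{(iii)}$] $X_q \sim X_p \times \PP^{\dim q - \dim p}$.
\end{enumerate}
\end{enumerate}
\end{corollary}

\begin{proof}
We use the standard facts recalled in \S \ref{SUBSECfacts}. Since $p$ is anisotropic, so is $\rho \perp -a\rho = \rho \otimes \form{1,-a}$. Up to similarity, $p$ and $\rho \perp \form{-a}$ are subforms of this form of codimensions $2^s-m$ and $2^s-1$, so (1) follows from Theorem \ref{THMmain}. Since $\ii(p) = m$, (2) follows from (1) and Karpenko's theorem. In (3), the implications (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) are clear. If (i) holds, then $\rho \perp -a\rho$ is isotropic over $F(q)$, so $q$ is similar to a subform of it. As $\dim q > 2^s$, we may apply (1) to both $p$ and $q$, and this gives (iii).
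\end{proof}

Thus two anisotropic Pfister neighbours have isomorphic function fields over $F$ exactly when they have the same dimension and the same Pfister form. The method also applies to two situations that are not covered by Theorem \ref{THMmain}. The first is that of \emph{half-neighbours}, a well-known source of stably birational forms that are not similar (see \cite{Hoffmann2}). Special cases were treated in \cite{Totaro2}. The second should be compared with the result of \cite{Totaro2} on a $16$-dimensional form of Vishik, which is ruled although it is not divisible by a binary form.

\begin{theorem} \label{THMfurther} \leavevmode
\begin{enumerate}
\item If $\dim p = \dim p' \geq 4$ and $p \perp p'$ is similar to an anisotropic Pfister form, then $X_p \sim X_{p'}$.
\item Let $q$ be a form of dimension $\geq 4$ and trivial discriminant. If $q$ becomes similar to a Pfister form over a quadratic extension of $F$, then $X_q$ is ruled.
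\end{enumerate}
\end{theorem}

Finally, Pfister \cite{Pfister} showed that a Pfister form satisfies an identity $\pi(x \cdot y) = \pi(x)\pi(y)$ in which $x \cdot y$ is linear in $y$ and rational in $x$. For generic $x$, one recovers $y$ from $x$ and $x \cdot y$ by linear algebra. We show that the product can be chosen so that one also recovers $x$ from $y$ and $x \cdot y$, as in a division algebra:

\begin{theorem} \label{THMdivision}
Let $\pi$ be an anisotropic Pfister form on a vector space $V$, and let $x$ and $y$ be independent generic vectors of $V$. Then there exists $T(x) \in \mathrm{GL}(V \otimes_F F(x))$ such that
$$ \pi\big(T(x)y\big) = \pi(x)\pi(y) \qquad \text{and} \qquad F\big(T(x)y,\,y\big) = F(x,y). $$
\end{theorem}

All of these results come from one construction. A \emph{spread} on a quadric is a family of linear subspaces such that a general point lies on exactly one member. We show that a spread on $\psi$ induces a spread on $\psi \perp -a\psi$ whose members have twice the dimension (Proposition \ref{PROPdoubling}). The double cover used for this is familiar: it underlies Rost's construction of norm varieties from symmetric squares \cite{Rost}, whose output for the prime $2$ was identified birationally with $X_{\rho \perp \form{-a}}$ by Nguyen \cite{Nguyen}. For earlier work on rational and birational maps between Pfister multiples, see \cite{Roussey,Totaro2}. The point here is that the construction takes linear fibrations to \emph{linear} fibrations, so that it can be iterated without any composition algebra. A linear fibration can then be cut by an arbitrary subspace, and in this step we follow the pattern of Totaro's arguments in \cite{Totaro1,Totaro2}.

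We do not settle Problem \ref{PROBzariski} or Conjecture \ref{CONJruled} for arbitrary forms. What is missing for the latter is discussed in Remark \ref{REMopen}.

\section{Preliminaries on Quadratic Forms and Quadrics} \label{SECprelim}

This section fixes notation and records the known results that we use. General references are \cite{EKM,Lam}. Throughout, $F$ is a field of characteristic not $2$ with algebraic closure $\Fb$.

\subsection{Basic Notions}
All quadratic forms, including subforms, are non-degenerate. The space of a form $q$ is denoted $V_q$, and for any $F$-vector space $V$ we put $\overline{V} := V \otimes_F \Fb$. We write $\pfister{a_1,\dots,a_r}$ for the Pfister form $\form{1,-a_1} \otimes \cdots \otimes \form{1,-a_r}$. If $\dim q \geq 3$, then the quadric $X_q \subset \PP(V_q)$ is smooth and geometrically integral, and it lies in no hyperplane. If such a form is anisotropic, then $F$ is infinite.

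A \emph{variety} is an integral separated $F$-scheme of finite type, and a \emph{point} of a variety is an $\Fb$-point. Points of $\PP(V)$ are identified with lines in $\overline{V}$, and points of the Grassmannian $\Gr(j,V)$ with $j$-dimensional subspaces of $\overline{V}$. For a vector bundle $\mathcal{E}$, we write $\PP(\mathcal{E})$ for the bundle of lines in $\mathcal{E}$.

\subsection{Pfister Forms and the First Witt Index} \label{SUBSECfacts}
We need the following facts, in which $q$ is anisotropic of dimension $\geq 3$.
\begin{itemize}
\item[(F1)] An isotropic Pfister form is hyperbolic. If an anisotropic Pfister form $\pi$ becomes isotropic over $F(q)$, then $q$ is similar to a subform of $\pi$ (\cite[Ch. X, \S\S 1, 4]{Lam}).
\item[(F2)] The form $q$ is hyperbolic over $F(q)$ if and only if it is similar to a Pfister form (\cite[Ch. X, \S 4]{Lam}).
\item[(F3)] If $\dim q = 2^s+m$ with $1 \leq m \leq 2^s$, then $\ii(q) \leq m$, with equality if $q$ is a Pfister neighbour (\cite{Hoffmann1}).
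\item[(F4)] If $\ii(q) = 1$, then $X_q$ is not ruled (\cite[Thm. 6.4]{Karpenko1}; see also \cite{Totaro1}).
\end{itemize}
We also recall the following for an arbitrary form $q$ of dimension $2j$. The $j$-dimensional totally isotropic subspaces of $\overline{V}_q$ form two connected families. Each family is defined over $F$ if the discriminant of $q$ is trivial (\cite[\S 85]{EKM}). Two members of the same family meet in a subspace of dimension congruent to $j$ modulo $2$.

\subsection{Two Geometric Lemmas}
Given two subbundles of a vector bundle on a reduced scheme, the dimension of the intersection of their fibres is upper semicontinuous. On any open set where it is constant, the intersections form a subbundle. We use this without further comment. The following criterion for birationality involves no question of separability.

\begin{lemma} \label{LEMgraph}
Let $U \subset \PP(V)$ be a locally closed subvariety, $B$ a variety, and $\mathcal{E}$ a subbundle of the trivial bundle $V \times B$. Let $\lambda \colon U \to B$ be a morphism such that $x \subset \mathcal{E}_{\lambda(x)}$ for every point $x$ of $U$. If $\dim U = \dim \PP(\mathcal{E})$, then $x \mapsto (\lambda(x),x)$ is an open immersion $U \to \PP(\mathcal{E})$.
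\end{lemma}

\begin{proof}
The graph of $\lambda$ is an immersion $U \to B \times \PP(V)$. Since $U$ is reduced, it factors through the closed subscheme $\PP(\mathcal{E})$. An immersion between varieties of the same dimension is an open immersion.
\end{proof}

Let $\OO(q)$ denote the orthogonal group of $q$, viewed as an algebraic group.

\begin{lemma} \label{LEMgeneral}
Suppose that $F$ is infinite. Let $Y$ be a variety, and let $\Omega$ be a non-empty open subset of $\OO(q) \times Y$. Then there exists $g \in \OO(q)(F)$ such that the open set $\Omega_g := \{ y \in Y \mid (g,y) \in \Omega \}$ is non-empty.
\end{lemma}

\begin{proof}
The image of $\Omega$ in $\OO(q)$ is open and non-empty. The identity component of $\OO(q)$ is a rational variety by the Cayley transform, and the other component is its translate by a reflection defined over $F$. Hence $\OO(q)(F)$ is Zariski dense in $\OO(q)$.
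\end{proof}

\section{Multiples of Pfister Forms and Spreads} \label{SECspreads}

In this section, we define spreads and construct them on all multiples of Pfister forms. The forms here are allowed to be isotropic.

\subsection{Spreads}

\begin{definition} \label{DEFspread}
Let $q$ be a form of dimension $\geq 3$, and let $j$ be a positive integer. A \emph{spread of rank $j$ on $q$} is a pair $(U,\Lambda)$, where $U \subset X_q$ is a non-empty open subset and $\Lambda \colon U \to \Gr(j,V_q)$ is an $F$-morphism, such that the following hold for every point $x$ of $U$:
\begin{itemize}
\item[(S1)] $\Lambda(x)$ is totally isotropic and contains $x$;
\item[(S2)] $\Lambda(x') = \Lambda(x)$ for every point $x'$ of $U$ with $x' \subset \Lambda(x)$.
\end{itemize}
The \emph{base} of the spread is the closure of $\Lambda(U)$ in $\Gr(j,V_q)$, with its reduced structure.
\end{definition}

Note that $2j \leq \dim q$ by (S1). A spread remains a spread if we shrink $U$ or multiply $q$ by a non-zero scalar.

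\begin{examples} \label{EXSbasic} \leavevmode
\begin{enumerate}
\item Every form $q$ of dimension $\geq 3$ has the spread of rank $1$ given by $U = X_q$ and $\Lambda(x) = x$.
\item A $2$-fold Pfister form is the reduced norm of a quaternion algebra $Q$. It has the spread of rank $2$ given on the whole quadric by $\Lambda(x) = x\overline{Q}$. Indeed, identify $\overline{Q}$ with the algebra of $2 \times 2$ matrices. Then $x$ is spanned by a matrix of rank one, and $x\overline{Q}$ consists of the matrices whose image lies in the image of that matrix.
\end{enumerate}
\end{examples}

\begin{lemma} \label{LEMstructure}
Let $(U,\Lambda)$ be a spread of rank $j$ on $q$ with base $B$, and let $\mathcal{L}$ be the tautological bundle on $B$. Then $\dim B = \dim X_q - j+1$, and the projection $\PP(\mathcal{L}) \to X_q$ is birational. In particular, $X_q \sim B \times \PP^{j-1}$.
\end{lemma}

\begin{proof}
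By (S1) and (S2), the fibre of $\Lambda$ through a point $x$ is $U \cap \PP(\Lambda(x))$. This is a non-empty open subset of a projective space of dimension $j-1$, which gives the formula for $\dim B$. Hence $\dim \PP(\mathcal{L}) = \dim U$. By Lemma \ref{LEMgraph}, the section $x \mapsto (\Lambda(x),x)$ of the projection is an open immersion.
\end{proof}

\subsection{Doubling}
The following proposition is the key to the article.

\begin{proposition} \label{PROPdoubling}
Let $\psi$ be a form of dimension $\geq 3$, and let $a \in F^\times$. If $\psi$ has a spread of rank $j$, then $q := \psi \perp -a\psi$ has a spread of rank $2j$.
\end{proposition}

\begin{proof}
Put $W := V_\psi$, let $b$ be the symmetric bilinear form on $W$ with $b(v,v) = \psi(v)$, and let $(U,\Lambda)$ be a spread of rank $j$ on $\psi$. The form $q$ is given on $W \oplus W$ by $q(v,w) = \psi(v) - a\psi(w)$. To a vector $(v,w) \in \overline{W} \oplus \overline{W}$ we attach the polynomial
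$$ f_{v,w}(t) := \psi(v-tw) = \psi(w)t^2 - 2b(v,w)t + \psi(v). $$
Let $z_1,z_2 \in \Fb$ be distinct elements with $z_1z_2 = a$. If $v-z_1w$ and $v-z_2w$ both lie on the cone $\psi = 0$, then $f_{v,w}$ vanishes at $z_1$ and $z_2$. Comparing leading and constant coefficients, we find that
\begin{equation} \label{EQroots}
f_{v,w}(t) = \psi(w)(t-z_1)(t-z_2) \qquad \text{and} \qquad q(v,w) = 0.
\end{equation}

\medskip
\noindent {\it Step 1: The open set.} Let $U_0 \subset X_q$ be the open subset on which $\psi(w) \neq 0$ and $b(v,w)^2 \neq \psi(v)\psi(w)$. At a point $[v,w]$ of $U_0$, the polynomial $f_{v,w}$ has two distinct roots $z_1,z_2$. They depend only on the point, and their product is $\psi(v)/\psi(w) = a$. The vectors
$$ v_1 := v - z_1w, \qquad v_2 := v - z_2w $$
satisfy $\psi(v_i) = 0$. They are non-zero, since $v = z_iw$ would give $b(v,w)^2 = \psi(v)\psi(w)$.

Ordering the roots defines an \'etale double cover $\widetilde{U}_0 \to U_0$ over $F$. On $\widetilde{U}_0$, the $z_i$ are regular functions and the $[v_i]$ are morphisms to $X_\psi$, and the deck involution exchanges the indices. The open subset of $\widetilde{U}_0$ on which both $[v_1]$ and $[v_2]$ lie in $U$ is stable under the involution. It is therefore the inverse image $\widetilde{U}'$ of an open subset $U' \subset U_0$.

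We claim that $U'$ is non-empty. Since $U$ is dense in $X_\psi$, it lies in no hyperplane, so it has points $[v_1]$ and $[v_2]$ with $b(v_1,v_2) \neq 0$. Choose distinct $z_1,z_2 \in \Fb$ with product $a$, and solve the equations $v_i = v - z_iw$ for $v$ and $w$. Then $w = (v_1-v_2)/(z_2-z_1)$, and so
$$ \psi(w) = -2b(v_1,v_2)/(z_2-z_1)^2 \neq 0. $$
By \eqref{EQroots}, $[v,w]$ is a point of $U_0$ with roots $z_1,z_2$, and hence a point of $U'$.

\medskip
\noindent {\it Step 2: The subspaces.} For a point $x = [v,w]$ of $U'$, with $z_i$ and $v_i$ as above, put
\begin{equation} \label{EQdouble}
\Lambda'(x) := \big\{ (v',w') \;\big|\; v'-z_1w' \in \Lambda([v_1]) \text{ and } v'-z_2w' \in \Lambda([v_2]) \big\}.
\end{equation}
Since $z_1-z_2$ is invertible on $\widetilde{U}'$, the map $(v',w') \mapsto (v'-z_1w',v'-z_2w')$ is an automorphism of the trivial bundle with fibre $W \oplus W$ over $\widetilde{U}'$. Thus \eqref{EQdouble} defines a subbundle of rank $2j$, i.e., an $F$-morphism $\widetilde{U}' \to \Gr(2j,W \oplus W)$. This morphism is invariant under the deck involution, and so descends to an $F$-morphism $\Lambda' \colon U' \to \Gr(2j,W \oplus W)$.

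\medskip
\noindent {\it Step 3: The axioms.} Since $v_i \in \Lambda([v_i])$, we have $(v,w) \in \Lambda'(x)$. Let $(v',w')$ be any vector in $\Lambda'(x)$, and put $v_i' := v'-z_iw'$. As $\Lambda([v_i])$ is totally isotropic, $\psi(v_i') = 0$. Hence \eqref{EQroots} applies to $(v',w')$ and gives $q(v',w') = 0$. This proves (S1).

Suppose moreover that $x' = [v',w']$ is a point of $U'$. Then $\psi(w') \neq 0$, so \eqref{EQroots} shows that the roots attached to $x'$ are again $z_1$ and $z_2$. By the definition of $U'$, the points $[v_i']$ lie in $U$. Since $v_i' \in \Lambda([v_i])$, condition (S2) for $\Lambda$ gives $\Lambda([v_i']) = \Lambda([v_i])$ for $i = 1,2$. Therefore $\Lambda'(x') = \Lambda'(x)$, which proves (S2).
\end{proof}

Iterating, we obtain:

\begin{theorem} \label{THMexistence}
Let $\pi$ be an $r$-fold Pfister form with $r \geq 1$, and let $\psi$ be a form of dimension $\geq 2$. Then $\pi \otimes \psi$ has a spread of rank $2^r$. In particular, a form similar to a Pfister form of dimension $2j \geq 4$ has a spread of rank $j$.
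\end{theorem}

\begin{proof}
Write $\pi = \pfister{a_1,\dots,a_r}$. If $\dim \psi \geq 3$, we start from the spread of rank $1$ on $\psi$ and apply Proposition \ref{PROPdoubling} with $a = a_1,\dots,a_r$ in turn. If $\dim \psi = 2$, then $\pfister{a_1} \otimes \psi$ is similar to a $2$-fold Pfister form. It has a spread of rank $2$ by Example \ref{EXSbasic} (2), and we apply Proposition \ref{PROPdoubling} with $a = a_2,\dots,a_r$. The last statement is the case $\dim \psi = 2$.
\end{proof}

\subsection{Moving a Spread}
Let $(U,\Lambda)$ be a spread of rank $j$ on $q$. For a point $g$ of $\OO(q)$ and a point $x$ of $gU$, put
$$ \Lambda_g(x) := g\Lambda(g^{-1}x). $$
The pairs $(g,x)$ with $x \in gU$ form an open subset of $\OO(q) \times X_q$, on which $\Lambda_g(x)$ is a morphism in $(g,x)$. If $g$ is defined over $F$, then $(gU,\Lambda_g)$ is a spread whose base is isomorphic to that of $(U,\Lambda)$.

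\begin{lemma} \label{LEMmoving}
Let $L \subset \overline{V}_q$ be a totally isotropic subspace of dimension $j$, and let $x_1,\dots,x_k$ be linearly independent lines in $L$. Then there exists $g \in \OO(q)(\Fb)$ such that $x_i \in gU$ and $\Lambda_g(x_i) = L$ for all $i$.
\end{lemma}

\begin{proof}
Choose a point $y$ of $U$. The set $U \cap \PP(\Lambda(y))$ is dense in $\PP(\Lambda(y))$, so it contains linearly independent points $y_1,\dots,y_k$. By (S2), $\Lambda(y_i) = \Lambda(y)$ for all $i$. Choose a linear isomorphism $\Lambda(y) \to L$ taking each $y_i$ to $x_i$. It is an isometry, as both spaces are totally isotropic, and so it extends to an element $g \in \OO(q)(\Fb)$ by Witt's theorem.
\end{proof}

\section{Main Results} \label{SECmain}

We can now prove the theorems of \S \ref{SECintro}. Fix a square root $\iota$ of $-1$ in $\Fb$. The general statement behind Theorem \ref{THMmain} is the following:

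\begin{theorem} \label{THMslicing}
Suppose that $F$ is infinite. Let $q$ be a form with a spread $(U,\Lambda)$ of rank $j$ and base $B$, and let $p \subset q$ be a subform of codimension $c < j$. Then $p$ has a spread of rank $j-c$, and
$$ X_p \sim B \times \PP^{j-c-1}. $$
If $c = j-1$, then there exists $g \in \OO(q)(F)$ such that $\Lambda_g$ restricts to a birational map from $X_p$ to the base of $(gU,\Lambda_g)$.
\end{theorem}

\begin{proof}
Put $V := V_q$, $P := V_p$ and $n := \dim q$. Since $c < j \leq n/2$ and $n \geq 3$, we have $\dim p \geq 3$. Consider the open set
$$ \Omega := \big\{ (g,x) \in \OO(q) \times X_p \;\big|\; x \in gU \text{ and } \Lambda_g(x) + \overline{P} = \overline{V} \big\}. $$
We first show that $\Omega$ is non-empty. Choose orthonormal bases $e_1,\dots,e_c$ of $\overline{P}^\perp$ and $f_1,\dots,f_{n-c}$ of $\overline{P}$. Let $L$ be the span of the vectors
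$$ e_k + \iota f_k \quad (1 \leq k \leq c), \qquad f_{c+2l-1} + \iota f_{c+2l} \quad (1 \leq l \leq j-c). $$
There are enough basis vectors for this, because $2j-c \leq n-c$. The space $L$ is totally isotropic of dimension $j$, and $L + \overline{P} = \overline{V}$. As $c < j$, it contains a point $x$ of $X_p$. Lemma \ref{LEMmoving} now provides $g$ with $x \in gU$ and $\Lambda_g(x) = L$, so that $(g,x)$ is a point of $\Omega$.

By Lemma \ref{LEMgeneral}, there is a $g \in \OO(q)(F)$ for which $U' := \Omega_g$ is a non-empty open subset of $X_p$. Replacing $(U,\Lambda)$ with $(gU,\Lambda_g)$, we may assume that $g = 1$. On $U'$, the space $\Lambda'(x) := \Lambda(x) \cap \overline{P}$ has constant dimension $j-c$. Conditions (S1) and (S2) for $\Lambda'$ follow at once from the same conditions for $\Lambda$. Thus $(U',\Lambda')$ is a spread of rank $j-c$ on $p$.

Let $B^0 \subset B$ be the open set of subspaces $M$ with $M + \overline{P} = \overline{V}$. It contains $\Lambda(U')$, and the spaces $M \cap \overline{P}$ form a vector bundle $\mathcal{E}$ of rank $j-c$ on $B^0$. By Lemma \ref{LEMstructure},
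$$ \dim \PP(\mathcal{E}) = (\dim X_q - j+1) + (j-c-1) = \dim X_q - c = \dim U'. $$
By Lemma \ref{LEMgraph}, the map $x \mapsto (\Lambda(x),x)$ is an open immersion $U' \to \PP(\mathcal{E})$. Hence $X_p \sim B \times \PP^{j-c-1}$. If $c = j-1$, then $\PP(\mathcal{E}) = B^0$, and we get the last statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THMmain}]
Since $q$ is anisotropic of dimension $\geq 4$, the field $F$ is infinite. By Theorem \ref{THMexistence}, $q$ has a spread of rank $2^r$. Let $B$ be its base, and apply Theorem \ref{THMslicing}.
\end{proof}

\subsection{Half-Neighbours}
Here we use the fact that a maximal totally isotropic subspace meets a subspace of half the total dimension exactly when it meets the orthogonal complement.

\begin{proof}[Proof of Theorem \ref{THMfurther} (1)]
Put $q := p \perp p'$, $j := \dim p$, $P := \overline{V}_p$ and $P' := \overline{V}_{p'}$. The field $F$ is infinite, and $q$ has a spread $(U,\Lambda)$ of rank $j$ by Theorem \ref{THMexistence}. If $L \subset \overline{V}_q$ is totally isotropic of dimension $j$, then $L^\perp = L$, so $(L \cap P)^\perp = L + P'$. It follows that
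\begin{equation} \label{EQduality}
\dim (L \cap P) = 2j - \dim (L+P') = \dim (L \cap P').
\end{equation}

Let $\Omega_0$ be the set of $(g,x) \in \OO(q) \times X_p$ such that $x \in gU$ and $\dim (\Lambda_g(x) \cap P) = 1$. This intersection always contains $x$, so $\Omega_0$ is open. By \eqref{EQduality}, the formula
$$ h(g,x) := \Lambda_g(x) \cap P' $$
defines a morphism $h \colon \Omega_0 \to X_{p'}$. Let $\Omega \subset \Omega_0$ be the open subset on which $h(g,x) \in gU$.

To see that $\Omega$ is non-empty, choose orthonormal bases $e_1,\dots,e_j$ of $P$ and $f_1,\dots,f_j$ of $P'$. Let $L$ be the span of the vectors
$$ e_1 + \iota e_2, \qquad f_1 + \iota f_2, \qquad e_k + \iota f_k \quad (3 \leq k \leq j). $$
Then $L$ is totally isotropic of dimension $j$, and $x_1 := L \cap P$ and $x_2 := L \cap P'$ are distinct lines. If $g$ is given by Lemma \ref{LEMmoving} for $L,x_1,x_2$, then $(g,x_1)$ is a point of $\Omega$.

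By Lemma \ref{LEMgeneral}, after moving the spread we may assume that $\Omega_1$ is a non-empty open subset of $X_p$. We now write $h \colon \Omega_1 \to X_{p'}$ for the morphism $x \mapsto \Lambda(x) \cap P'$. Let $U'$ be the open set of points $x'$ of $U \cap X_{p'}$ with $\dim (\Lambda(x') \cap P') = 1$. By \eqref{EQduality} again, $h'(x') := \Lambda(x') \cap P$ defines a morphism $h' \colon U' \to X_p$.

For a point $x$ of $\Omega_1$, the point $h(x)$ lies in $U$ and is contained in $\Lambda(x)$. By (S2), $\Lambda(h(x)) = \Lambda(x)$. Hence $h(x)$ lies in $U'$, and $h'(h(x)) = x$. Since $\Omega_1$ is reduced, $h' \circ h$ is the inclusion of $\Omega_1$ in $X_p$, so $h$ is an immersion. As $X_p$ and $X_{p'}$ have the same dimension, $h$ is birational.
\end{proof}

\subsection{Quadratic Descent}
The intersection of two spreads is again a spread. This allows us to descend a spread along a quadratic extension, though its rank may drop.

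\begin{proof}[Proof of Theorem \ref{THMfurther} (2)]
Let $E/F$ be the quadratic extension in question, with non-trivial automorphism $\tau$. Write $\dim q = 2j$. Then $j$ is a power of $2$ greater than $1$, and so is even. By Theorem \ref{THMexistence}, $q_E$ has a spread $(U,\Lambda)$ of rank $j$. Its Galois conjugate $(U^\tau,\Lambda^\tau)$ is another spread on $q_E$.

Let $j'$ be the smallest value of $\dim (\Lambda(x) \cap \Lambda^\tau(x))$ on $U \cap U^\tau$, and let $U'$ be the open set on which it is attained. Since both spaces contain $x$, we have $j' \geq 1$. The formula $\Lambda'(x) := \Lambda(x) \cap \Lambda^\tau(x)$ defines an $E$-morphism from $U'$ to the Grassmannian of $j'$-dimensional subspaces. Both $U'$ and $\Lambda'$ are invariant under $\tau$, so they descend to $F$. Condition (S1) is clear. If $x'$ is a point of $U'$ contained in $\Lambda'(x)$, then $\Lambda(x') = \Lambda(x)$ and $\Lambda^\tau(x') = \Lambda^\tau(x)$, so (S2) holds as well. Thus $q$ has a spread of rank $j'$ over $F$.

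Since $U$ is geometrically irreducible, $\Lambda$ takes its values in one of the two families of maximal totally isotropic subspaces. That family is defined over $F$, because $q$ has trivial discriminant. Hence $\Lambda^\tau$ takes its values in the same family, and $j' \equiv j \equiv 0 \pmod 2$. Therefore $j' \geq 2$, and $X_q$ is ruled by Lemma \ref{LEMstructure}.
\end{proof}

\subsection{Division in Pfister's Identity}

\begin{proof}[Proof of Theorem \ref{THMdivision}]
The case $\dim \pi = 1$ is trivial, so let $j := \dim \pi \geq 2$. Choose $e \in V$ with $\pi(e) = 1$, and put $K := F(t)$ for an indeterminate $t$. By Theorem \ref{THMexistence}, the form $q := \pi_K \perp -t\pi_K$ on $V_K \oplus V_K$ has a spread $(U,\Lambda)$ of rank $j$. Let $p$ be the restriction of $q$ to $V_K \oplus Ke$, a subform of codimension $j-1$. By Theorem \ref{THMslicing}, after moving the spread we may assume that $\Lambda$ restricts to a birational map from $X_p$ to the base $B$.

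The function field of $X_p$ is $F(x)$, with $t = \pi(x)$, and its generic point is $[x,e]$. Hence $B$ also has function field $F(x)$. The generic fibre of its tautological bundle $\mathcal{L}$ is a $j$-dimensional subspace $L \subset V_{F(x)} \oplus V_{F(x)}$ on which the form $\pi \perp -\pi(x)\pi$ vanishes. Since $\pi$ remains anisotropic over $F(x)$, the space $L$ meets each of the two summands trivially. Thus
$$ L = \{ (T(x)v,v) \mid v \in V_{F(x)} \} $$
for some $T(x) \in \mathrm{GL}(V_{F(x)})$, and $\pi(T(x)y) = \pi(x)\pi(y)$.

By Lemma \ref{LEMstructure}, the total space of $\mathcal{L}$ maps birationally onto the affine cone
$$ \{ (w,y) \mid \pi(w) = t\pi(y) \} $$
over $K$. The function field of the total space is $F(x,y)$. That of the cone is $F(w,y)$, since $t = \pi(w)/\pi(y)$. The map between them is given by $w = T(x)y$, and so $F(T(x)y,y) = F(x,y)$.
\end{proof}

\section{Optimality of Theorem \ref{THMmain} and Examples} \label{SECoptimality}

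In this last section, we check that the numerical bounds above cannot be improved in general, and we illustrate the results over iterated Laurent series fields.

\subsection{Optimality}

\begin{proposition} \label{PROPoptimal}
Let $q$ be an anisotropic form of dimension $\geq 3$.
\begin{enumerate}
\item Every spread on $q$ has rank at most $\ii(q)$.
\item The form $q$ has a spread of rank $\frac{1}{2}\dim q$ if and only if it is similar to a Pfister form.
\item In Theorem \ref{THMmain}, suppose that $\dim \psi = 2^l+1$ for some $l \geq 0$. Then $B$ is not ruled.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The value of $\Lambda$ at the generic point of $X_q$ is a totally isotropic subspace defined over $F(q)$.

(2) This follows from (1), (F2) and Theorem \ref{THMexistence}.

(3) We have $B \sim X_p$ for a subform $p \subset q$ of codimension $2^r-1$. Then $\dim p = 2^{r+l}+1$, so $\ii(p) = 1$ by (F3), and $X_p$ is not ruled by (F4).
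\end{proof}

The bound $c < 2^r$ in Theorem \ref{THMmain} is also sharp. For $r \geq 2$ and indeterminates $t_i$, the form $\pfister{t_1,\dots,t_{r+1}}$ contains both $\pfister{t_1,\dots,t_r}$ and $\pfister{t_2,\dots,t_{r+1}}$ in codimension $2^r$. These two forms are not similar, so their quadrics are not even stably birational, by (F1).

\begin{remark} \label{REMopen}
We do not know whether every anisotropic form $q$ has a spread of rank $\ii(q)$. By Theorem \ref{THMslicing}, a positive answer would prove Conjecture \ref{CONJruled}. It would also show that the subforms of $q$ of any fixed codimension less than $\ii(q)$ define birational quadrics. A rational map satisfying (S1) with $j = \ii(q)$ always exists, by the definition of $\ii(q)$, so the whole difficulty lies in (S2).
\end{remark}

\subsection{Examples}
In the first two examples, $F = \mathbb{C}(\!(t_1)\!) \cdots (\!(t_5)\!)$, and we identify $F^\times/F^{\times 2}$ with $\mathbb{F}_2^5$. For a subset $A \subset \mathbb{F}_2^5$, let $q_A$ be the diagonal form whose entries are the elements of $A$. By Springer's theorem on complete discretely valued fields, $A \mapsto q_A$ is a bijection from subsets to isometry classes of anisotropic forms. Under this bijection, subforms correspond to subsets and scaling corresponds to translation. The full set gives the Pfister form $\pfister{t_1,\dots,t_5}$.

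\begin{example}
The $17$-element subsets give $\binom{32}{17}/32 = 17\,678\,835$ similarity classes of Pfister neighbours, and hence as many pairwise non-isomorphic quadrics of dimension $15$. Only $31$ of these classes are special in the sense of \cite{AO}, namely those for which $A$ contains an affine hyperplane. By Corollary \ref{CORneighbours}, all of the quadrics are birational to one variety $B$. Moreover, $X_{q_A} \sim B \times \PP^{|A|-17}$ for every $A$ with $|A| \geq 17$.
\end{example}

\begin{example}
Let $\epsilon_1,\dots,\epsilon_5$ be the standard basis of $\mathbb{F}_2^5$, and let $H$ be the span of $\epsilon_1,\dots,\epsilon_4$. Put $C := \{0,\epsilon_1,\epsilon_2\}$ and $D := \epsilon_5 + \{0,\epsilon_3,\epsilon_4\}$. Let $A := (H \setminus C) \cup D$, and let $A'$ be its complement. A translation taking $A$ to $A'$ would have to exchange the two cosets of $H$, and then take $D$ to $C$, which is impossible. Thus the $16$-dimensional forms $q_A$ and $q_{A'}$ are not similar. Their quadrics are birational by Theorem \ref{THMfurther} (1).
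\end{example}

\begin{example}
Let $F$ be arbitrary, and let $\psi_1,\dots,\psi_m$ be $m \geq 2$ forms of dimension $4$ with the same discriminant $d$, which we assume is not a square. The form $q := \psi_1 \otimes \cdots \otimes \psi_m$ has trivial discriminant, and it becomes similar to a Pfister form over $F(\sqrt{d})$. By Theorem \ref{THMfurther} (2), $X_q$ is ruled.
\end{example}

\end{document}
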